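# Quenched universality of the complexity of the spherical $p$-spin model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the spherical pure $p$-spin model, $p\ge3$, with i.i.d. couplings of mean zero, variance one and finite $2p$-th moment. We prove that with high probability the Hamiltonian is a Morse function, and that its numbers of critical points and of local minima at every energy grow at the Gaussian exponential rates. The couplings need no density and no Gaussian component, so random signs are included. The moment exponent $2p$ is optimal.

## 1. Introduction

Fix $p\ge3$. Let $(J_I)_{I\in[N]^p}$ be i.i.d., with a law that does not depend on $N$ and satisfies
$$\mathbb EJ_I=0,\qquad \mathbb EJ_I^2=1,\qquad \mathbb E|J_I|^{2p}<\infty. \tag{1.1}$$
On the sphere $|\sigma|^2=N$ set
$$H_N(\sigma)=N^{-(p-1)/2}\sum_IJ_I\sigma_I,\qquad \sigma_I=\sigma_{i_1}\cdots\sigma_{i_p}.$$
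Let $\mathrm{Crt}_N(B)$ and $\mathrm{Min}_N(B)$ be the numbers of critical points and of local minima with $H_N/N\in B$. Let $\mu_{sc}$ be the semicircle law on $[-2,2]$, and put
$$E_\infty=2\sqrt{\tfrac{p-1}p},\qquad \Omega(t)=\int\log|\lambda-t|\,d\mu_{sc}(\lambda),\qquad \Sigma(u)=\frac{1+\log(p-1)-u^2}2+\Omega\Big(\frac{2u}{E_\infty}\Big).$$
The function $\Sigma$ is even and decreasing in $|u|$. It vanishes at a point $E_0>E_\infty$.

**Known results.** For Gaussian couplings, Auffinger, Ben Arous and Černý [ABČ] showed that $\Sigma$ is the exponential rate of the *mean* count, called the annealed complexity. Subag [S] proved that the count concentrates around its mean for energies in $(-E_0,-E_\infty)$. Subag and Zeitouni [SZ] extended this to higher energies when $p\ge32$.

For other laws, Sawhney and Sellke [SS] proved universality of the free energy and the ground state. The results on complexity concern the mean count.

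- Chen, Lu and Sen [CLS] proved that the annealed complexity is universal for couplings $\sqrt{1-t}\,G+\sqrt t\,J$, with $G$ Gaussian, $J$ strictly subgaussian and $t<1$.
- Kivimae and McKenna [KM] proved the annealed lower bound for subexponential $J$ and for mixed models, again with $t<1$.
- Kim [K] proved universality of a regularized annealed count. He also showed that the true annealed complexity is not universal, even for subgaussian laws matching $2p$ Gaussian moments.

The mean can be dominated by rare samples. For random signs it is infinite [CLS, Remark 1.4]. We determine the count in a typical sample. Below, "whp" means with probability tending to one.

**Theorem 1.** *Assume (1.1), and let $B$ be an open interval.*

(a) *Whp $H_N$ is a Morse function. More precisely, all eigenvalues of the spherical Hessian at all critical points have modulus at least $e^{-CN}$.*

(b) *If $B$ meets $(-E_0,E_0)$, then $\frac1N\log\mathrm{Crt}_N(B)\to\sup_B\Sigma$ in probability. If $\sup_B\Sigma<0$, then $\mathrm{Crt}_N(B)=0$ whp.*

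(c) *If $B$ meets $(-E_0,-E_\infty)$, then $\frac1N\log\mathrm{Min}_N(B)\to\sup_{B\cap(-\infty,-E_\infty)}\Sigma$ in probability.*

In particular, there are $(p-1)^{N/2+o(N)}$ critical points and $(p-1)^{N/2}e^{-N(p-2)/p+o(N)}$ local minima.

To my knowledge, the typical count was not known for any non-Gaussian law. Part (b) appears to be new even for Gaussian couplings when $3\le p<32$ and $B\subset(-E_\infty,E_\infty)$. The theorem covers Kim's examples, so their non-universality comes entirely from atypical samples.

The exponent $2p$ cannot be lowered. If a lower moment is infinite, single large couplings make $\max|H_N|/N$ diverge along a subsequence (compare [SS]), and the second half of (b) fails.

**Method.** There is no Kac–Rice formula for discrete couplings, so we work with the volume of approximate critical points.

For the upper bound we estimate this volume at a superexponentially small resolution. This requires a Littlewood–Offord bound for all $N$ dependent coordinates of the gradient, which rests on Lemma 5. The treatment of compressible and arithmetically structured points adapts ideas of Rudelson and Vershynin [RV] and Tikhomirov [Ti]. Nguyen [N] proved nondegeneracy for systems of *independent* polynomials. The splitting into large and small coordinates follows [SS] and [CLS].

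For the lower bound we prescribe $o(N)$ coordinates of the point. One block is arithmetically generic and yields a sharp local limit theorem, hence a second moment estimate. A second block is zero. It supplies independent rows of the Hessian, in the spirit of [CTV], and this lets us pass from approximate to exact critical points.

## 2. Notation and a priori estimates

We write $|\cdot|$ for the Euclidean norm of vectors, matrices and tensors, $\mathbb S$ for the unit sphere in $\mathbb R^N$, and $g$ for a standard Gaussian vector. For $S\subset[N]$, $x_S$ is the restriction of $x$ to $S$. For a multi-index $I$, $x_I$ is the monomial and $\partial_\theta x_I$ is its derivative in direction $\theta$.

Constants $c,C$ do not depend on $N$. In the expressions $C\gamma$ and $C\delta$ they do not depend on $\gamma$ or $\delta$. All $o(\cdot)$ terms are uniform in the points considered.

For a tensor $Y$ let $f_Y(x)=\sum_IY_Ix_I$ and $\|Y\|=\max_{\mathbb S}|f_Y|$. By polarization, every derivative of $f_Y$ has operator norm at most $C\|Y\|$ on the unit ball. Put $f=f_J$ and
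$$F(x,u)=N^{-1/2}\nabla f(x)-pux,\qquad M(x)=N^{-1/2}\nabla^2f(x).$$
Let $A(x,u)$ be the compression of $M(x)-pu$ to $x^\perp$.

By Euler's identity, the zeros of $F$ on $\mathbb S\times\mathbb R$ correspond to the critical points $\sqrt Nx$ of $H_N$ with energy $Nu$, and $A$ is the spherical Hessian there. The differential $DF$ is block triangular with diagonal blocks $A$ and $-p$. At a zero it is block diagonal.

Let $\mu_p$ be the semicircle law on $[-pE_\infty,pE_\infty]$, and let $\Phi(u)=\int\log|\lambda-pu|\,d\mu_p(\lambda)$. Then
$$\mathrm{vol}(\mathbb S)\,(N/2\pi p)^{N/2}e^{-Nu^2/2}=e^{N(\Sigma(u)-\Phi(u))+o(N)}. \tag{2.1}$$
Given a resolution $\epsilon$, set
$$T=\epsilon^{-2},\qquad W(x,u)=(N/2\pi\epsilon^2)^{N/2}\exp\big(-N|F(x,u)|^2/2\epsilon^2\big).$$
Thus $\mathbb EW$ is $N^{N/2}$ times the density of $\nabla f(x)+\epsilon g$ at $pu\sqrt Nx$.

We use Talagrand's inequality [Ta]: a convex $L$-Lipschitz function of independent variables in $[-K,K]$ deviates by $t$ from its mean or median with probability at most $Ce^{-ct^2/K^2L^2}$.

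By [SS, Theorem 1.5], the ground state energy per spin of a symmetric tensor converges to the Gaussian value when its independent entries are standardly rescaled copies of a law satisfying (1.1). Apply this in dimension $pN$, where an off-diagonal block is an i.i.d. tensor, and polarize. It follows that $\|Y\|\le C_p(N\,\mathbb EY_I^2)^{1/2}$ whp for i.i.d. entries with any fixed centered law of finite $2p$-th moment.

Given $\gamma>0$, we may therefore choose a constant $K$ such that $\bar J_I=J_I1_{|J_I|\le K}-\mathbb E[J_I1_{|J_I|\le K}]$ has variance in $[1-\gamma,1]$ and
$$\|J\|\le C\sqrt N,\qquad \|J-\bar J\|\le\gamma\sqrt N\qquad\text{whp}. \tag{2.2}$$

**Lemma 2.** *For every $\gamma>0$ there is $\delta>0$ such that whp, for all $L\subset[N]$ with $|L|\le\delta N$ and all $y$ supported on $L$ with $|y|\le1$,*
$$|f(y)|\le C\gamma\sqrt N,\qquad \Big||(\nabla f(y))_{L^c}|-\sqrt{pN}\,|y|^{p-1}\Big|\le C\gamma\sqrt N.$$

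*Proof.* By (2.2) we may replace $J$ by $\bar J$. For fixed $L$ and $y$, both $f_{\bar J}(y)$ and $|(\nabla f_{\bar J}(y))_{L^c}|$ are convex $p$-Lipschitz functions of $\bar J$. The first has mean zero. The second has mean square $p(N-|L|)|y|^{2p-2}\operatorname{Var}\bar J_I$. Deviations of size $\gamma\sqrt N$ have probability at most $Ce^{-c\gamma^2N/K^2}$. For small $\delta$ this beats a net of $\binom N{\lfloor\delta N\rfloor}(3/\gamma)^{\delta N}$ points. ∎

Let $\mathrm{sp}(x)$ be the distance from $x$ to the vectors with at most $\delta_0N$ nonzero coordinates. By Lemma 2 and (2.2), we can fix $\delta_0>0$ so small that whp
$$|F(x,u)|\ge\tfrac12\quad\text{for all $u$ and all $x\in\mathbb S$ with }\mathrm{sp}(x)\le2\delta_0. \tag{2.3}$$
We also take $\delta_0$ small enough that $\{\mathrm{sp}\le\delta_0\}$ has normalized measure at most $e^{-cN}$.

Call an entry *large* if $|J_I|>K_N:=N^{1/2-1/(8p)}$. The expected number of large entries is $O(N^{1/4})$. Let $J^\le$ be $J$ with its large entries set to zero.

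**Lemma 3.** *There is $c_1\in(0,\frac1{10})$ such that the following holds with probability at least $1-\exp(-N^{1+c_1})$. For every $x\in\mathbb S$, the spectral distribution of $M^\le(x)=N^{-1/2}\nabla^2f_{J^\le}(x)$ is within Kolmogorov distance $N^{-c_1}$ of $\mu_p$. Whp the same holds for $M(x)$, with distance $2N^{-c_1}$.*

*Proof.* Let $\eta=N^{-1/(16p)}$ and $\psi(\lambda)=\sqrt{(\lambda-E)^2+\eta^2}$, where $|E|\le pE_\infty+1$. Fourier inversion and Duhamel's formula bound the third derivative of $\operatorname{tr}\psi$ in a direction $\Delta$ by $C\eta^{-2}|\Delta|^3$.

We have $|\nabla^2x_I|\le C$ and $\sum_I|\nabla^2x_I|^2\le CN^2$. Hence replacing the $J_I$ one at a time by Gaussians changes $\mathbb E\frac1N\operatorname{tr}\psi(M(x))$ by $O(N^{-1/2}\eta^{-2})$. In the Gaussian case $M(x)$ is a rescaled GOE matrix plus a rank two matrix of bounded expected norm. So the expectation is $\int\psi\,d\mu_p+O(N^{-1/4})$. Also $\mathbb E|M-M^\le|^2=O(1)$ by (1.1). Therefore
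$$\mathbb E\tfrac1N\operatorname{tr}\psi(M^\le(x))=\int\psi\,d\mu_p+O(\eta).$$

As in [GZ], $\frac1N\operatorname{tr}\psi(M^\le(x))$ is a convex $(C/N)$-Lipschitz function of $J^\le$. It deviates by $\eta$ with probability at most $C\exp(-cN^{1+1/(8p)})$. This permits a union bound over a net of pairs $(x,E)$ of mesh $N^{-2p}$.

Thus the integral of $|\lambda-E|$ against the spectral distribution is within $O(\eta)$ of its value for $\mu_p$, uniformly in $x$ and $E$. Difference quotients in $E$ with step $\sqrt\eta$ give Kolmogorov distance $O(\sqrt\eta)$. Finally, each large entry changes $M(x)$ by a matrix of rank at most $p$. ∎

## 3. Arithmetic estimates

Let $d(z)$ be the Euclidean distance from a vector, matrix or tensor $z$ to the integer lattice. It satisfies the triangle inequality.

Call a law *admissible* if it dominates $(1-o(1))$ times the law of $J_I$ on intervals increasing to $\mathbb R$ as $N\to\infty$. If $Y'$ is an independent copy of $Y$, then $|\mathbb Ee^{\mathrm isY}|\le\exp(-\frac12\mathbb E[1-\cos s(Y-Y')])$. So for independent admissible $Y_I$ and a real array $s=(s_I)$,
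$$\prod_I|\mathbb Ee^{\mathrm is_IY_I}|\le e^{-(1-o(1))|s|^2/2}\quad\text{if }\|s\|_\infty=o(1), \tag{3.1}$$
$$\prod_I|\mathbb Ee^{\mathrm is_IY_I}|\le\mathbb E_\xi\, e^{-c\,d(\xi s)^2}\quad\text{for all }s. \tag{3.2}$$
Here $\xi$ is distributed as $|J_I-J_I'|/2\pi$ conditioned on a fixed interval $[1/C,C]$ of positive probability. Inequality (3.2) uses $1-\cos2\pi t\ge8d(t)^2$ and Jensen's inequality.

Let $C_0=2\delta_0^{-3/2}$. A unit vector $w\in\mathbb R^m$ is *flat* if $\|w\|_\infty\le C_0/\sqrt m$. It is *$\kappa$-Diophantine* if it is flat and
$$d(tw)\ge\min(|t|,\kappa\sqrt m)\qquad\text{for all }|t|\le T^5. \tag{3.3}$$
In the next two lemmas, $\kappa$ is sufficiently small in terms of $C_0$, and $T\ge m$.

**Lemma 4.** *If $\kappa\sqrt m\ge1$, the flat unit vectors that are not $\kappa$-Diophantine have normalized measure at most $CT^{10}(C\kappa)^{m-1}$.*

*Proof.* Flatness gives $d(tw)=|t|$ for $|t|\le\sqrt m/2C_0$. If (3.3) fails, then $d(tw)\le2\kappa\sqrt m$ for some integer $t\in[\sqrt m/2C_0,\,T^5+1]$. For each such $t$ there are at most $(Ct/\sqrt m)^m$ relevant lattice points. Each accounts for a cap of measure at most $(C\kappa\sqrt m/t)^{m-1}$. Sum over $t$. ∎

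The next lemma controls an $m$-parameter family of matrices using only the one-parameter condition (3.3).

**Lemma 5.** *Let $w$ be $\kappa$-Diophantine with $\kappa^3\sqrt m\ge1$. For every $\alpha\in\mathbb R^m$ with $|\alpha|\le T^2$,*
$$d(\alpha w^\top+w\alpha^\top)\ge\min(|\alpha|,\kappa^3\sqrt m).$$

*Proof.* Let $U=\alpha w^\top+w\alpha^\top$, so that $|U|\ge|\alpha|$. Suppose $U$ equals an integer matrix plus $E$, with $|E|<\kappa^3\sqrt m$. It suffices to show that all entries of $U$ are at most $1/2$ in modulus, since then $d(U)=|U|$.

Put $b=\kappa^{3/2}\sqrt m$. For the constants $C$ that occur below, (3.3) gives
$$|t|\le T^5\ \text{ and }\ d(tw)\le Cb\quad\Longrightarrow\quad|t|\le Cb. \tag{3.4}$$

*Step 1: random integer relations.* Let $R=\kappa^3\mathrm{Id}+T^4ww^\top$. Sample $a\in\mathbb Z^m$ with probability proportional to $e^{-\pi a^\top Ra}$. Poisson summation shows that a Gaussian sum over a shifted lattice is largest at zero shift. Completing the square gives $\mathbb Ee^{2\pi\langle a,v\rangle}\le e^{\pi v^\top R^{-1}v}$, and hence $\mathbb E\,aa^\top\preceq R^{-1}$.

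With probability at least $0.9$, therefore,
$$|Ea|\le10b,\qquad |\langle a,w\rangle\alpha|\le10b,\qquad |\langle a,\alpha\rangle|\le T^5.$$
Since $\langle a,\alpha\rangle w=Ua-\langle a,w\rangle\alpha$, (3.4) then gives $|\langle a,\alpha\rangle|\le20b$. Put $s_0=C_0/\sqrt m$. As $s_0b$ is small,
$$\mathbb E\cos(2\pi s\langle a,\alpha\rangle)\ge\tfrac12\qquad(0\le s\le s_0).$$

*Step 2: duality.* Write $\varrho(X)=\sum_{y\in X}e^{-\pi y^\top R^{-1}y}$. By Poisson summation the last expectation equals $\varrho(\mathbb Z^m+s\alpha)/\varrho(\mathbb Z^m)$. Banaszczyk's inequality [B, Lemma 1.5] says that the points of any coset with $y^\top R^{-1}y>m$ contribute at most $2\cdot4^{-m}\varrho(\mathbb Z^m)$. Hence some $y\in\mathbb Z^m+s\alpha$ has $y^\top R^{-1}y\le m$. Splitting $y$ along $w$ and $w^\perp$, we get a number $\omega(s)$ with
$$|\omega(s)|\le T^3,\qquad d(s\alpha-\omega(s)w)\le b.$$

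*Step 3: linearization.* By (3.4), $|\omega(s)+\omega(s')-\omega(s+s')|\le3b$ whenever $s,s'\ge0$ and $s+s'\le s_0$. Let $\tau=\omega(s_0)/s_0$, $e(s)=\omega(s)-\tau s$ and $e^*=\sup|e|$. Doubling gives $|e(s)|\le(e^*+3b)/2$ for $s\le s_0/2$. Since $|e(s)+e(s_0-s)|\le3b$, it follows that $e^*\le9b$. Thus
$$d(s(\alpha-\tau w))\le10b\qquad(|s|\le s_0). \tag{3.5}$$

Row $i$ of $U$ equals $(\alpha_i+\tau w_i)w+w_i(\alpha-\tau w)$ and lies within $b$ of the lattice. By (3.4) and (3.5), $\|\alpha+\tau w\|_\infty\le11b$. In particular $|s_0(\alpha+\tau w)|\le Cb$. Now (3.5) at $s=s_0$ gives $d(2s_0\tau w)\le Cb$, so $s_0|\tau|\le Cb$. Therefore $\|\alpha\|_\infty\le Cb$, and the entries of $U$ are $O(\kappa^{3/2})$. ∎

From now on $\kappa=(\log N)^{-1/20}$.

## 4. The upper bound and the Morse property

In this section $\epsilon=\exp(-N\sqrt{\log\log N})$.

Let $\mathcal U=\{x\in\mathbb S:\mathrm{sp}(x)\ge\delta_0\}$. For $x\in\mathcal U$, the set
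$$S=\{i:\ \delta_0/\sqrt2\le\sqrt N|x_i|\le\delta_0^{-1/2}\}$$
has at least $\delta_0^3N/2$ elements. Let $S'$ consist of its first $k=\lfloor N/\sqrt{\log N}\rfloor$ elements.

Call $x\in\mathcal U$ *generic* if $x_S/|x_S|$ is $\kappa$-Diophantine and $x_{S'}/|x_{S'}|$ is $N^{-1/4}$-Diophantine. Let $\mathcal G$ be the set of generic points. Lemma 4 and a union bound over $S$ and $S'$ give
$$\mathrm{vol}(\mathcal U\setminus\mathcal G)\le e^{-cN\log\log N}\,\mathrm{vol}(\mathbb S). \tag{4.1}$$
For generic $x$ and $1\le q\le p$, applying (3.3) to each row gives
$$d(tx_S^{\otimes q})^2\ge c\min(t^2,\kappa^2N^q)\qquad(|t|\le T^5). \tag{4.2}$$

### 4.1 The density of the gradient

For $x\in\mathcal G$ let $Q(\theta)=\sum d(\partial_\theta x_I)^2$, summed over all $I$ whose last two indices lie in $S$.

**Lemma 6.** *For fixed $c',C'>0$ and large $N$, the integral of $e^{-c'Q(\theta)}$ over $c'N^{0.6}\le|\theta|\le C'T$ is at most $\exp(-N^{1.1})$.*

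*Proof.* We first show that
$$Q(\theta)\ge c\min(|\theta|^2,\kappa^6N^2)\qquad(|\theta|\le C'T). \tag{4.3}$$
We may assume that $Q(\theta)$ is at most a small constant times $\kappa^6N^2$. Write $\theta_S=\tau x_S+\beta$ with $\beta\perp x_S$, and let $w=x_S/|x_S|$.

Fix the first $p-2$ indices to be $I'\in S^{p-2}$. The resulting $S\times S$ slice of $\partial_\theta x^{\otimes p}$ is $\alpha w^\top+w\alpha^\top$, where
$$\alpha=|x_S|\big(x_{I'}\theta_S+\tfrac12(\partial_\theta x_{I'})x_S\big). \tag{4.4}$$
Here $|\alpha|\ge cN^{-(p-2)/2}|\beta|$. Summing Lemma 5 over the slices gives $|\beta|^2\le CQ(\theta)$. Hence $\theta'=\theta-\beta$ satisfies $Q(\theta')\le CQ(\theta)$.

Let $\hat\theta=\theta'+(p-1)\tau x$. For $I=(i,I'')$ with $I''\in S^{p-1}$, we have $\partial_{\theta'}x_I=\hat\theta_ix_{I''}$. By (4.2), $|\hat\theta|^2\le CQ(\theta)$. Since $\hat\theta_S=p\tau x_S$, also $\tau^2\le CQ(\theta)$. This proves (4.3).

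Next we bound $\int_{|\theta|\le C'T}e^{-c'Q/2}$ crudely. Keep only the terms $I=(i,I'')$ with $i\notin S'$ and $I''\in(S')^{p-1}$. For fixed $\theta_{S'}$, the terms with first index $i$ sum to $d(\theta_ix_{S'}^{\otimes(p-1)}+z_i)^2$ for some fixed tensor $z_i$.

If $N^p\le|t|\le2C'T$, then (3.3) gives $d(tx_{S'}^{\otimes(p-1)})^2\ge k^2N^{-1/2}$. So the set of $\theta_i$ for which the above sum is at most $N^{1.2}$ has diameter at most $N^p$. Each $\theta_i$-integral is therefore at most $2N^p$, and
$$\int_{|\theta|\le C'T} e^{-c'Q/2}\le(2C'T)^k(2N^p)^N\le\exp\big(N^2(\log N)^{-0.4}\big).$$

By (4.3), $e^{-c'Q}\le e^{-c|\theta|^2}+e^{-c\kappa^6N^2}e^{-c'Q/2}$. Since $\kappa^6=(\log N)^{-0.3}$, the lemma follows. ∎

For $x\in\mathcal G$ put
$$L=\{i:|x_i|>N^{-0.45}\},\qquad D=[N]\setminus L,\qquad \eta=|x_L|^2.$$
Then $|L|\le N^{0.9}$, $S\subset D$ and $\eta\le1-\delta_0^2$. Let $\mathcal I$ be the set of multi-indices with at least two positions in $D$.

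**Lemma 7.** *If the $Y_I$ are independent and admissible, then $\sum_{I\in\mathcal I}Y_I\nabla x_I+\epsilon g$ has density at most $e^{o(N)}(2\pi p(1-\eta))^{-N/2}$.*

*Proof.* The density is at most $(2\pi)^{-N}$ times the integral of the modulus of the characteristic function. The region $|\theta|>T$ is negligible because of the factor $e^{-\epsilon^2|\theta|^2/2}$. The region $N^{0.6}\le|\theta|\le T$ is negligible by (3.2) and Lemma 6.

Split the remaining ball according to the set $\Theta=\{i:|\theta_i|>N^{0.3}\}$. It has at most $N^{0.6}$ elements, so there are $e^{o(N)}$ choices. Let $D'=D\setminus\Theta$, and note that $|x_{D'}|^2=1-\eta-o(1)$. Keep only the $I\in(L\cup D')^p$ with at least two positions in $D'$. These satisfy $|\partial_\theta x_I|\le pN^{-0.15}$, so (3.1) applies.

Let $\theta^\perp$ be the component of $\theta_{D'}$ orthogonal to $x_{D'}$. In each block of $\partial_\theta x^{\otimes p}$ indexed by a pattern in $\{L,D'\}^p$, a term containing $\theta^\perp$ is orthogonal to all other terms. Summing over the retained patterns gives
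$$\sum(\partial_\theta x_I)^2\ge p\big((\eta+|x_{D'}|^2)^{p-1}-\eta^{p-1}\big)|\theta^\perp|^2\ge(1-o(1))\,p(1-\eta)|\theta^\perp|^2.$$
Integrate over $\theta^\perp$. The other $O(N^{0.9})$ directions contribute a factor $e^{o(N)}$. ∎

In particular,
$$\mathbb P(|F(x,u)|\le r)\le(Cr)^N\qquad(x\in\mathcal G,\ u\in\mathbb R,\ r\ge\epsilon). \tag{4.5}$$

### 4.2 The volume of approximate critical points

Set $\mathcal V(u)=\int_{\mathbb S}W(x,u)1\{|F(x,u)|\le3\epsilon\}\,dx$. When (2.2) holds, $\mathcal V$ vanishes outside a fixed interval $[-C,C]$.

**Proposition 8.** *For each $\gamma>0$ there is an event $\mathcal E$, holding whp, such that uniformly in $|u|\le C$,*
$$\mathbb E[1_{\mathcal E}\mathcal V(u)]\le\exp\big(N(\Sigma(u)-\Phi(u)+C\gamma)\big).$$

*Proof.* Include in $\mathcal E$ the conclusions of (2.2), (2.3) and Lemma 2. Then $F$ is $C$-Lipschitz for bounded $u$, and only points with $\mathrm{sp}(x)\ge2\delta_0$ matter.

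*Non-generic points.* By (4.1), every such point is within $\delta_0$ of $\mathcal G$. For $r=2^j\epsilon\le\delta_0$ with $j\ge0$, consider those whose distance to $\mathcal G$ lies in $[r,2r)$, and take a maximal $r$-separated subset. The caps of radius $r/2$ around its points are disjoint and lie in $\mathcal U\setminus\mathcal G$. So the subset has at most $e^{-cN\log\log N}(C/r)^{N-1}$ points.

Move each of these points to a generic point within distance $2r$, and discretize $u$ with mesh $r$. If $|F(x,u)|\le3\epsilon$ for some $x$ at this distance from $\mathcal G$, then $|F|\le Cr$ at one of the resulting pairs. By (4.5) this has probability at most $C^Ne^{-cN\log\log N}$. There are at most $N^2$ values of $r$. So we may include in $\mathcal E$ that $|F(x,u)|\le3\epsilon$ forces $\operatorname{dist}(x,\mathcal G)<\epsilon$.

For $x$ within $\epsilon$ of $\mathcal G$, (4.5) gives $\mathbb P(\mathcal E,\ |F(x,u)|\le3\epsilon)\le(C\epsilon)^N$. By (4.1), non-generic points contribute at most $C^Ne^{-cN\log\log N}$ to the expectation.

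*Generic points.* Fix $L$, at a cost of a factor $e^{o(N)}$. Let $h=(\nabla f_{\bar J}(x_L))_D$. This vector depends only on $x_L$ and on entries outside $\mathcal I$. On $\mathcal E\cap\{|F|\le3\epsilon\}$ we have
$$|h|^2\le(p\eta^{p-1}+C\gamma)N,\qquad \Big|\langle h,x_D\rangle+\sum_{\mathcal I}\bar J_Ix_I-u\sqrt N\Big|\le C\gamma\sqrt N.$$
Keep the indicator of the first inequality. Bound the indicator of the second by
$$\exp\Big(u\sqrt N\langle h,x_D\rangle+u\sqrt N\sum_{\mathcal I}\bar J_Ix_I-Nu^2+C\gamma N\Big).$$

For $I\in\mathcal I$ we have $\sqrt N|x_I|\le N^{-0.4}$. So tilting the law of $J_I$ by $e^{u\sqrt Nx_I\bar J_I}$ leaves it admissible. By Lemma 7, conditionally on the entries outside $\mathcal I$,
$$\mathbb E\Big[We^{u\sqrt N\sum_{\mathcal I}\bar J_Ix_I}\Big]\le\Big(\frac N{2\pi p(1-\eta)}\Big)^{N/2}\exp\Big(\frac{Nu^2}2\sum_{\mathcal I}x_I^2+o(N)\Big),$$
where $\sum_{\mathcal I}x_I^2=1-\eta^p-p\eta^{p-1}(1-\eta)$.

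Now integrate over all $x\in\mathbb S$ with $|x_L|^2\le1-\delta_0^2$. Given $x_L$, the spherical average of $e^{u\sqrt N\langle h,x_D\rangle}$ is at most $\exp(Nu^2|h|^2(1-\eta)/2|D|)$. The exponents involving $u$ therefore total at most $-Nu^2/2+C\gamma N$.

Finally, $x_L$ has density $e^{o(N)}(1-\eta)^{(N-|L|-2)/2}$. This cancels $(1-\eta)^{-N/2}$ up to a factor $e^{o(N)}$. Conclude by (2.1). ∎

### 4.3 Proof of (a) and of the upper bounds

Let $z$ be a zero of $F$, possibly degenerate. Put $\mathsf D=DF(z)$ and $\tau=2\epsilon^{1/4}$. In the tangent chart at $z$, $F=\mathsf Dv+O(|v|^2)$. On the ellipsoid $|\mathsf Dv|^2+\tau^2|v|^2\le4\epsilon^2$ we have
$$|v|\le\epsilon^{3/4},\qquad |F|\le3\epsilon,\qquad N|F|^2/\epsilon^2=N|\mathsf Dv|^2/\epsilon^2+o(1).$$
A Gaussian integral over this ellipsoid gives
$$\int_{|v|\le\epsilon^{3/4}}W\,1\{|F|\le3\epsilon\}\ \ge\ c\,\det(\mathsf D^\top\mathsf D+\tau^2)^{-1/2}. \tag{4.6}$$

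By Proposition 8, whp $\int\mathcal V(u)\,du\le e^{CN}$. Since $\|\mathsf D\|_{op}\le C$ and $\tau$ is superexponentially small, (4.6) forces the least singular value of $\mathsf D$ to be at least $e^{-CN}$ at every zero. This proves (a).

By Taylor's formula the zeros are then $e^{-CN}$-separated, so the regions in (4.6) are disjoint. By Lemma 3, $\det(\mathsf D^\top\mathsf D+\tau^2)^{1/2}\le e^{N\Phi(u)+o(N)}$ at a zero of energy $u$. Thus whp
$$\mathrm{Crt}_N(B)\le e^{o(N)}\int_{\operatorname{dist}(u,B)\le\epsilon^{3/4}}e^{N\Phi(u)}\mathcal V(u)\,du.$$
Proposition 8 and Markov's inequality give $\mathrm{Crt}_N(B)\le\exp(N\sup_B\Sigma+C\gamma N)$ whp, for every $\gamma>0$. This proves the upper bound and the last assertion in (b).

By Lemma 3, whp every local minimum has energy at most $-E_\infty+o(1)$. This gives the upper bound in (c).

## 5. A local limit theorem

From now on, fix $u\in(-E_0,E_0)$ and take $\epsilon=N^{-20p}$. The word "generic" keeps its meaning from Section 4. Whp $\max|J_I|\le\sqrt N$, so we replace $J_I$ by $J_I1\{|J_I|\le\sqrt N\}$. This affects neither $\bar J$, nor $J^\le$, nor any statement that holds whp.

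Partition $[N]=S\sqcup Z\sqcup V$ with $|S|=m=\lfloor N^{0.6}\rfloor$ and $|Z|=\lfloor N^{1-c_1/2}\rfloor$. Flat vectors in $\mathbb R^S$ have measure at least $c^m$, so Lemma 4 provides a $\kappa$-Diophantine $w\in\mathbb R^S$. Put $\rho=N^{-0.2}$ and
$$\mathcal X=\Big\{x\in\mathbb S:\ x_S=\rho w,\ \ x_Z=0,\ \ \|x\|_\infty\le\frac{\log N}{\sqrt N},\ \ \Big|\sum_ix_i^3\Big|\le N^{-0.8}\Big\}.$$
This set occupies a fraction $1-o(1)$ of a sphere of dimension $|V|-1$. Its volume in that dimension is $e^{o(N)}\mathrm{vol}(\mathbb S)$. Let $\nu$ be the uniform probability measure on $\mathcal X$.

Consider $\ell\in\{1,2\}$ points $x^a\in\mathcal X$. If $\ell=2$, assume that $r=\langle x^1,x^2\rangle$ stays a fixed distance from $\pm1$. Constants in this section may depend on that distance. For $\theta=(\theta^a)\in\mathbb R^{\ell N}$ put
$$s_q(\theta)=\sum_a\partial_{\theta^a}(x^a)^{\otimes q},\qquad q\in\{p-1,p\}.$$

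We need the singular values of $s_q$ when $\ell=2$. If both $\theta^a$ are orthogonal to $x^1$ and $x^2$, then $|s_q(\theta)|^2=q(|\theta|^2+2r^{q-1}\langle\theta^1,\theta^2\rangle)$. The remaining directions form a four-dimensional space with orthogonal image. The equation $s_q(\theta)=0$ says that the polynomial $\sum_a\langle\theta^a,z\rangle\langle x^a,z\rangle^{q-1}$ vanishes. By unique factorization, $s_q$ is injective unless $q=\ell=2$, in which case its kernel is spanned by $(x^2,-x^1)$. By compactness, the nonzero singular values of $s_q$ lie in $[c,C]$. The same bounds are immediate for $\ell=1$.

Call a pair *typical* if the following three conditions hold:

- $|r|\le2N^{-0.4}$;
- $|\sum_ix_i^ax_i^bx_i^c|\le N^{-0.8}$ for all $a,b,c\in\{1,2\}$;
- $(x^1-x^2)/|x^1-x^2|$ is generic as a unit vector in $\mathbb R^V$.

Under $\nu\otimes\nu$, atypical pairs have measure at most $\exp(-cN^{0.2})$. This follows from (4.1) and the subgaussian tails of linear forms on a sphere. Put $\theta^*=(x^2-x^1/3,\ -x^1+x^2/3)$.

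**Lemma 9.** *Let $|\theta|\le CT$. If $(p,\ell)=(3,2)$, assume that the pair is typical or that $\theta\perp\theta^*$. Then*
$$d(s_p(\theta))^2\ge c\min(|\theta|^2,N^{1.02}).$$

*Proof.* We use the elementary inequality
$$\sum_j\min(y_j,b)\ge\min\Big(\sum_jy_j,\ nb\Big)\qquad\text{if }0\le y_i\le\frac1n\sum_jy_j\text{ for all }i. \tag{5.1}$$
Assume $d(s_p(\theta))^2\le N^{1.02}$. It suffices to show that $\|\theta\|_\infty\le CN^{0.91}$. All entries of $s_p(\theta)$ are then $o(1)$, so $d(s_p(\theta))=|s_p(\theta)|\ge c|\theta|$.

Write $\theta_S^a=\tau^a\rho w+\beta^a$ with $\beta^a\perp w$. As in (4.4), the $S\times S$ slice at $I'\in[N]^{p-2}$ has the form required by Lemma 5, with $|\alpha|^2\ge\rho^2|\sum_ax^a_{I'}\beta^a|^2$. These lower bounds sum to at least $c\rho^2|\beta|^2$, and each is at most $N^{-1+o(1)}\rho^2|\beta|^2$. By Lemma 5 and (5.1),
$$N^{1.02}\ge\min(c\rho^2|\beta|^2,\ N^{1.6-o(1)}).$$
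Hence $|\beta|^2\le CN^{1.42}$, and so $d(s_p(\theta-\beta))^2\le CN^{1.42}$.

Let $\tilde\theta^a=\theta^a-\beta^a+\tau^ax^a/(p-1)$. Restricting the last index of $s_p(\theta-\beta)$ to $S$ gives $s_{p-1}(\tilde\theta)\otimes\rho w$. Write $\tilde\theta=\mu(x^2,-x^1)+\tilde\theta'$, where $\tilde\theta'$ is orthogonal to the kernel of $s_{p-1}$. The first term is present only if $(p,\ell)=(3,2)$. Each entry of $s_{p-1}(\tilde\theta')$ is at most $N^{-1/2+o(1)}|\tilde\theta'|$. By (3.3) and (5.1),
$$CN^{1.42}\ge\min(c\rho^2|\tilde\theta'|^2,\ N^{1.6-o(1)}),$$
so $|\tilde\theta'|\le CN^{0.91}$.

The change of variables is inverted by $\theta^a-\beta^a=\tilde\theta^a-\langle\tilde\theta_S^a,w\rangle x^a/(p\rho)$. Therefore
$$\theta=\mu\theta^*+\theta',\qquad|\theta'|\le CN^{1.11},\qquad\|\theta'\|_\infty\le CN^{0.91}.$$

It remains to show that $|\mu|\le CN^{1.11}$ when $(p,\ell)=(3,2)$. This is clear if $\theta\perp\theta^*$. For a typical pair, use the identity $s_3(\theta^*)=(x^2-x^1)^{\otimes3}$. It gives $d(\mu(x^2-x^1)^{\otimes3})\le CN^{1.11}$, and (4.2) with $q=3$ gives the bound. ∎

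Let the $Y_I$ be i.i.d. and admissible, with
$$|Y_I|\le\sqrt N,\quad \mathbb EY_I^4\le C,\quad|\mathbb EY_I|\le CN^{-p/2-3/4},\quad|\mathbb EY_I^2-1|\le CN^{-7/4}. \tag{5.2}$$
These conditions hold for the truncated $J_I$. They also hold after reweighting its law by $\exp(1\{|J_I|>K_N\})$.

Put $X=(\nabla f_Y(x^a))_a$ and $y=pu\sqrt N(x^a)_a$. Let $\varphi$ be the density of $X+\epsilon g$ at $y$. Let $\varphi_0$ be the density at $y$ of $\mathcal N(0,\Gamma)$, where $\theta^\top\Gamma\theta=|s_p(\theta)|^2$. Note that $\varphi_0\ge e^{-CN}$.

**Proposition 10.** *For one point, or for a typical pair, $\varphi=(1+o(1))\varphi_0$. For every pair, $\varphi\le\exp(N^{0.06})\varphi_0$.*

*Proof.* Let $h=\Gamma^{-1}y$. Each $h^a$ is a combination of the points $x^b$ with coefficients $O(\sqrt N)$. Put $\zeta=h+\mathrm i\theta$ and $z=s_p(\zeta)$. Exponential tilting and Fourier inversion give
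$$\varphi=(2\pi)^{-\ell N}\int e^{\epsilon^2\zeta\cdot\zeta/2-\zeta\cdot y}\prod_I\mathbb Ee^{z_IY_I}\,d\theta, \tag{5.3}$$
where the dot product is bilinear. Since $\|\operatorname{Re}z\|_\infty\le N^{-1+o(1)}$, the tilted laws are admissible. By (3.2), Lemma 9 and the Gaussian factor, the region $|\theta|>N^{0.51}$ contributes at most $\exp(-cN^{1.02})$ for one point or a typical pair.

For $|\theta|\le N^{0.51}$ we have $|z|^2\le CN^{1.02}$ and $\|z\|_\infty\le N^{-0.49+o(1)}$. By Taylor expansion and (5.2), the integrand equals
$$\exp\big(-\tfrac12h\cdot y-\tfrac12\theta^\top\Gamma\theta+\mathrm{Err}\big),\qquad \mathrm{Err}=\frac{\mathbb EY_I^3}6\sum_Iz_I^3+O\Big(\sum_I|z_I|^4\Big)+o(1).$$
As $|\operatorname{Re}z_I^3|\le3|\operatorname{Re}z_I||z_I|^2$, we have $\operatorname{Re}\mathrm{Err}\le N^{0.05}$ throughout this ball. This bound does not use typicality.

Under $\mathcal N(0,\Gamma^{-1})$, outside a set of measure $\exp(-cN^{0.1})$, we have $|\theta|\le N^{0.51}$, $\|\theta\|_\infty\le N^{0.05}$, and $|\sum_i\theta_i^ax_i^bx_i^c|\le N^{-0.3}$ for all $a,b,c$. We claim that $\mathrm{Err}=o(1)$ for such $\theta$. We now have $\|z\|_\infty\le N^{0.06-(p-1)/2}$. This handles the quartic term, and also the cubic term if $p\ge4$.

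If $p=3$, then $\sum z_I^3$ is a sum of boundedly many products of three factors $\sum_i\alpha_i\alpha'_i\alpha''_i$. Each vector is one of the $x^a$ or $\zeta^a$, and each product contains three $\zeta$'s in total. A factor containing $0,1,2$ or $3$ of them is respectively
$$O(N^{-0.8}),\quad O(N^{-0.3}),\quad O(N^{0.53}),\quad O(N^{1.08}).$$
The possible distributions are $(3,0,0)$, $(2,1,0)$ and $(1,1,1)$, and each gives $o(1)$. This proves the first assertion.

For a general pair, note that the noise is still Gaussian with covariance $\epsilon^2\mathrm{Id}$ after tilting. So the tilted density is at most $\epsilon^{-1}$ times the maximal density of its projection onto $(\theta^*)^\perp$. At a cost $C/\epsilon$, we may thus replace (5.3) by the integral of the modulus over that hyperplane. There Lemma 9 applies, and $\operatorname{Re}\mathrm{Err}\le N^{0.05}$ gives the second assertion. ∎

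## 6. The second moment

For $x\in\mathcal X$ let $\Lambda_x=W(x,u)/\mathbb EW(x,u)$. Let $\mathbb P_x$ be the law of $J$ reweighted by $\Lambda_x$. By Proposition 10 and (2.1),
$$\mathrm{vol}(\mathcal X)\,\mathbb EW(x,u)=e^{N(\Sigma(u)-\Phi(u))+o(N)},\qquad \Lambda_x\le N^{CN}. \tag{6.1}$$

We do not yet know that (2.2) holds under $\mathbb P_x$, so we use a substitute. Let $\mathcal R$ be the event that:

1. the conclusion of Lemma 3 holds for $M^\le$;
2. $J^\le=Y+R$ with $\|Y\|\le C\sqrt N$ and $|R|\le N^{1-1/(16p)}$;
3. there are at most $\sqrt N$ large entries.

**Lemma 11.** *The event $\mathcal R$ holds whp under $\mathbb P$, and under $\mathbb P_x$ uniformly in $x\in\mathcal X$.*

*Proof.* The expected number of pairs of large entries sharing an index is $O(N^{-1/2})$. If there is no such pair, then $\|J-J^\le\|\le\sqrt N$. So whp $J^\le$ lies in the convex set $\{\|Y\|\le C\sqrt N\}$. Talagrand's inequality for the distance to this set shows that condition 2 fails with probability at most $C\exp(-cN^{1+1/(8p)})$. Since $\Lambda_x\le N^{CN}$, conditions 1 and 2 also hold whp under $\mathbb P_x$.

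Let $n$ be the number of large entries. Apply Proposition 10 to both laws mentioned after (5.2). This gives $\mathbb E_xe^n=(1+o(1))\mathbb Ee^n\le\exp(CN^{1/4})$, and condition 3 follows. ∎

**Lemma 12.** *On $\mathcal R$, for every fixed $\delta>0$ and all $x_0\in\mathbb S$,*
$$\int_{|x-x_0|\le\delta}\Lambda_x\,\nu(dx)\le\exp\big(-N\Sigma(u)+C\delta N+o(N)\big).$$

*Proof.* View the symmetrization of $R$ as an $N\times N^{p-1}$ matrix. It has at most $N^{1-1/(8p)}$ singular values above $\sqrt N$. Let $\Pi$ be the orthogonal projection that kills the corresponding left singular vectors and every coordinate occurring in a large entry.

The map $G=\Pi F(\cdot,u)$ has first and second derivatives bounded by $C$ on the unit ball. For $x\in\mathbb S$, $DG(x)$ differs from $M^\le(x)-pu$ by a matrix of rank $O(N^{1-c})$. So its singular value distribution is within Kolmogorov distance $N^{-c}$ of the law of $|\lambda-pu|$ under $\mu_p$. The same is true after restriction to a tangent space of $\mathcal X$.

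Outside $\mathcal Z=\{x\in\mathcal X:|F(x,u)|\le N\epsilon\}$ we have $W\le e^{-N^2}$, so only $\mathcal Z$ matters. Consider a ball with center $x_1\in\mathbb S$ and radius $t\in[\epsilon^{3/4},\delta]$. If $x,x'\in\mathcal Z$ lie in this ball and $|x-x'|\ge t/2$, then
$$|DG(x_1)(x-x')|\le C(t+N^{-1})|x-x'|.$$
Project onto the right singular vectors with singular value at most $2C(t+N^{-1})$. This preserves at least half the length of $x-x'$, and the image has dimension at most $CN(t+N^{-c})$. Hence the part of $\mathcal Z$ in the ball is covered by $\exp(CN(t+N^{-c}))$ balls of radius $t/2$ centered in $\mathcal Z$.

Iterating over $O(\log N)$ scales covers $\mathcal Z\cap\{|x-x_0|\le\delta\}$ by $e^{C\delta N+o(N)}$ balls of radius $\epsilon^{3/4}$.

In each of these balls use $|F|\ge|G|$, and replace $G$ by its affine approximation in the tangent chart of $\mathcal X$. On $\mathcal Z$ this changes the exponent in $W$ by $O(N^2\epsilon^{1/2})=o(1)$. Perform the Gaussian integral along the directions with singular value above $N^{-c}$. The product of these singular values is $e^{N\Phi(u)+o(N)}$. Each of the remaining $O(N^{1-c})$ dimensions costs a factor $N^C$. So the integral of $W$ over the ball is at most $e^{-N\Phi(u)+o(N)}$. Now use (6.1). ∎

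**Proposition 13.** *The total mass $\mathcal M=\int\Lambda_x\,\nu(dx)$ converges to $1$ in $L^1(\mathbb P)$.*

*Proof.* We have $\mathbb E\mathcal M=1$, and $\mathbb E[\mathcal M1_{\mathcal R}]\to1$ by Lemma 11. It suffices to prove $\mathbb E[\mathcal M^21_{\mathcal R}]\le1+o(1)$.

Since $\Sigma(u)>0$, Lemma 12 shows that pairs with $\min_\pm|x^1\pm x^2|\le\delta$ contribute $o(1)$ for small fixed $\delta$. For the other pairs, drop $1_{\mathcal R}$ and apply Proposition 10.

The Gaussian cross covariance of the two gradients is $pr^{p-1}\mathrm{Id}+p(p-1)r^{p-2}x^2(x^1)^\top$. Put
$$\Delta=1-r^{2p-2}+(p-1)r^{p-2}(1-r^2),\qquad q(r)=\frac{r^p-r^{2p-2}}\Delta.$$
Solving $\Gamma h=y$ gives $h^1=\frac{u\sqrt N}{p\Delta}\big[(1+(p-1)r^{p-2})x^1-pr^{p-1}x^2\big]$, and symmetrically for $h^2$. Thus $h\cdot y=2Nu^2(1-q(r))$. The Gaussian two-point density divided by the product of the one-point densities is therefore
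$$\mathcal K(r)=b(r)\,(1-r^{2p-2})^{-N/2}e^{Nu^2q(r)},$$
where $b$ does not depend on $N$, is continuous on $(-1,1)$, and has $b(0)=1$.

Under $\nu\otimes\nu$ we have $r=\rho^2+(1-\rho^2)r'$, where $r'$ has density at most $C\sqrt N(1-r'^2)^{(|V|-3)/2}$. Fix a small $r_0>0$ and consider three ranges.

For $|r|\le2N^{-0.4}$ we have $\mathcal K(r)=1+o(1)$. Typical pairs contribute at most $1+o(1)$. Atypical pairs contribute at most $C\exp(N^{0.06}-cN^{0.2})$.

For $2N^{-0.4}<|r|\le r_0$ we have $|r'|\ge|r|/2$ and $\mathcal K(r)\le Ce^{CN|r|^3}$. The integrand is at most $C\sqrt N\exp(N^{0.06}-cNr^2)$, which is negligible.

For $|r|>r_0$ we use Subag's inequality [S, Lemma 7]. In our notation, it states that for $|u|<E_0$,
$$\frac12\log\frac{1-r^2}{1-r^{2p-2}}+u^2q(r)<0\qquad(0<|r|<1).$$
Since $r$ is bounded away from $0$ and $\pm1$, this range contributes an exponentially small amount. ∎

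Let $\mathbf P$ be the joint law of $(x,J)$ obtained by sampling $x\sim\nu$ and then $J\sim\mathbb P_x$. Its $J$-marginal has density $\mathcal M$. By Proposition 13, *every property of $J$ that holds whp under $\mathbb P$ also holds whp under $\mathbf P$*. This includes (2.2) and Lemma 3.

## 7. From approximate to exact critical points

**Lemma 14.** *Whp under $\mathbf P$, the matrix $A(x,u)$ has no eigenvalue in $[-N^{-8p},N^{-8p}]$.*

*Proof.* Let $O=[N]\setminus Z$. In the decomposition $x^\perp=x_O^\perp\oplus\mathbb R^Z$, write
$$A=\begin{pmatrix}A_0&A_1\\A_1^\top&A_2\end{pmatrix}.$$
Because $x_Z=0$, the block $A_j$ depends only on entries $J_I$ with exactly $j$ positions in $Z$. Moreover $W$ factorizes, so the following groups of entries are independent under $\mathbb P_x$:

- the entries with no position in $Z$;
- for each $i\in Z$, the entries with one position equal to $i$ and the others in $O$, whose law is reweighted by $\exp(-(\partial_if(x))^2/2\epsilon^2)$;
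- all remaining entries, which keep their product law.

Let $\mathcal N$ be the span of the eigenvectors of $A_0$ with eigenvalue in $[-1/N,1/N]$. Lemma 3, applied to the subtensor on $O$, gives $\dim\mathcal N\le CN^{1-c_1}$ whp. Condition on the first group.

*Step 1: $A_1^\top$ is well conditioned on $\mathcal N$.* Fix a unit vector $v\in\mathcal N$. The coordinates $\partial_v\partial_if(x)$, $i\in Z$, of $\sqrt NA_1^\top v$ are independent. Each has characteristic function $\chi(t)/\chi(0)$, where
$$\chi(t)=\int e^{-\epsilon^2\omega^2/2}\,\mathbb E\exp\big(\mathrm i\omega\,\partial_if(x)+\mathrm it\,\partial_v\partial_if(x)\big)\,d\omega.$$
For fixed $(\omega,t)$, the expectation tends to $\exp(-p\omega^2/2-p(p-1)t^2/2)$, because all coefficients are at most $N^{-1/2+o(1)}$.

To dominate the integrand, note that $d(\omega x^{\otimes(p-1)})^2\ge\min(\omega^2,N)$ for $|\omega|\le CT$. For $|\omega|\le N^{0.9}$ this holds because all entries are $o(1)$. For larger $|\omega|$, restrict the last index to $S$ and use (3.3) and (5.1). By (3.2), the expectation is bounded by $C_t\exp(-c\min(\omega^2,N))$ for $|\omega|\le T$, and the range $|\omega|>T$ is negligible.

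Hence each coordinate converges in law to a centered Gaussian of variance $p(p-1)\ge6$, uniformly in $x$ and $v$. It exceeds $1$ in modulus with probability at least $1/2$. So $|A_1^\top v|\ge N^{-1/2}$ except with probability $2^{-|Z|}$.

Deterministically $\|A\|_{op}\le N^p$, and $|Z|\gg\dim\mathcal N\cdot\log N$. A net argument now gives, whp,
$$|A_1^\top v|\ge\frac{|v|}{2\sqrt N}\qquad\text{for all }v\in\mathcal N. \tag{7.1}$$

*Step 2: the diagonal entries.* Put $\eta=N^{-8p}$. Suppose $(v,v')$ is a unit eigenvector of $A$ with eigenvalue in $[-\eta,\eta]$. If $|v'|\le N^{-3p}$, then $|A_0v|$ and $|A_1^\top v|$ are at most $2N^{-2p}$. The first bound places $v$ within $2N^{1-2p}$ of $\mathcal N$, and the second then contradicts (7.1).

So $(v'_i)^2\ge N^{-6p-1}$ for some $i\in Z$, and $\operatorname{Im}(A-\mathrm i\eta)^{-1}_{ii}\ge N^{2p-1}/2$. By the Schur complement formula, $A_{ii}$ lies in an interval of length $4N^{1-2p}$ determined by the other entries of $A$.

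Choose $j_0$ with $|x_{j_0}|\ge N^{-1/2}$. For $j\in S$ let $Y_j=J_{(i,i,j,j_0,\dots,j_0)}$. These variables belong to the third group and affect no entry of $A$ except $A_{ii}$. They enter it through $\sum_jY_jw_j$, with a coefficient of modulus at least $N^{-p}$. By Esseen's inequality, (3.2) and (3.3), this sum lies in a given interval of length $4N^{1-p}$ with probability at most
$$CN^{1-p}\int_{|t|\le N^{p-1}}e^{-c\min(t^2,\kappa^2m)}\,dt\le CN^{1-p}.$$
A union bound over $i\in Z$ finishes the proof. ∎

**Lemma 15.** *If $u<-E_\infty$, then $A(x,u)\succeq c\,\mathrm{Id}$ whp under $\mathbf P$.*

*Proof.* Fix $\gamma>0$, and take $K$ and $\bar J$ as in (2.2). Let $t$ be a tensor with $|t|^2=O(N)$ and $\langle t,x^{\otimes p}\rangle=o(\sqrt N)$. We claim that
$$\log\mathbb E_xe^{\langle t,\bar J\rangle}\le C_K|t|^2+o(N), \tag{7.2}$$
and that $C_K$ may be replaced by $1/2$ if $\|t\|_\infty=o(1)$.

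Put $t^0=u\sqrt Nx^{\otimes p}$, and tilt $\mathbb P$ by $e^{\langle t,\bar J\rangle+\langle t^0,J\rangle}$. All entries stay admissible except the $O(N^{1.008})$ entries with $|t_I|>N^{-0.004}$. Discarding these lowers $d(s_p(\theta))^2$ by $O(N^{1.008})$ and $|s_p(\theta)|^2$ by $o(|\theta|^2)$. Use (3.1) for $|\theta|\le N^{0.51}$, and (3.2) with Lemma 9 elsewhere. This bounds the tilted density of $\nabla f(x)+\epsilon g$ by $e^{o(N)}(2\pi p)^{-N/2}$.

Undo the tilt as in (5.3) and divide by $\mathbb EW$. Since $\mathbb Ee^{\langle t^0,J\rangle}=e^{Nu^2/2+o(N)}$, we obtain
$$\mathbb E_xe^{\langle t,\bar J\rangle}\le e^{o(N)}\,\tilde{\mathbb E}e^{\langle t,\bar J\rangle},$$
where $\tilde{\mathbb E}$ refers to the product law tilted by $e^{\langle t^0,J\rangle}$ alone. Under this law the $\bar J_I$ are bounded by $2K$ and have variance at most $1+o(1)$. Their means are $t_I^0\,\mathbb E[\bar J_IJ_I]+O((t_I^0)^2)$, so $\tilde{\mathbb E}\langle t,\bar J\rangle=o(N)$. Hoeffding's lemma gives (7.2), and Taylor expansion gives the refinement.

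Let $\bar M=N^{-1/2}\nabla^2f_{\bar J}(x)$. A unit vector $v$ with at most $N^{0.2}$ nonzero coordinates has $\langle v,x\rangle=o(1)$. Apply (7.2) to small multiples of $\pm\sqrt N\,\partial_v^2x^{\otimes p}$, and take a union bound over a net of size $e^{o(N)}$. It follows that whp $|v^\top\bar Mv|\le\gamma$ for all such $v$.

For a general unit vector $v\perp x$, let $v'$ be its restriction to the coordinates with $|v_i|>N^{-0.1}$. There are at most $N^{0.2}$ of these. Put
$$t=-\frac{\sqrt N}{2\sqrt{p(p-1)}}\,(\partial_v^2-\partial_{v'}^2)\,x^{\otimes p}.$$
Then $\|t\|_\infty=o(1)$ and $\langle t,x^{\otimes p}\rangle=o(\sqrt N)$. Also $|t|^2=\frac N2|vv^\top-v'v'^\top|^2+o(N)\le\frac N2+o(N)$.

Let $\mathsf B$ be the compression of $-M(x)/\sqrt{p(p-1)}$ to $x^\perp$. The refined form of (7.2), Markov's inequality and (2.2) give, whp,
$$\int e^{Nv^\top\mathsf Bv/2}\,dv\le e^{N/4+C\gamma N},$$
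where $v$ is uniform on the unit sphere of $x^\perp$.

We now use [GM, Theorem 6]. If the spectral distribution of $\mathsf B$ tends to $\mu_{sc}$ and its extreme eigenvalues converge, the largest to $\lambda\ge2$, then $N^{-1}$ times the logarithm of this integral tends to $\frac12(\lambda-1-\Omega(\lambda))$. This limit is strictly increasing in $\lambda$ and equals $1/4$ at $\lambda=2$.

Since $\gamma$ is arbitrary, passing to subsequences shows that $\lambda_{\max}(\mathsf B)\le2+o(1)$ whp. Hence $A\succeq p(|u|-E_\infty)-o(1)$. ∎

**Proof of the lower bounds in Theorem 1.** Whp under $\mathbf P$, three things hold:

- $|F(x,u)|\le N\epsilon=N^{1-20p}$, because $W\le e^{-N^2}$ otherwise;
- the first two derivatives of $F$ near $(x,u)$ are bounded by $C$, by (2.2);
- $\|DF(x,u)^{-1}\|_{op}\le CN^{8p}$, by Lemma 14.

Since $N^{16p}N^{1-20p}\to0$, the Newton–Kantorovich theorem gives a zero of $F$ within distance $1/N$ of $(x,u)$. If $u<-E_\infty$, this zero is a local minimum by Lemma 15.

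Call $x\in\mathcal X$ *good* if such a zero exists, and is a local minimum in the case $u<-E_\infty$. We have shown that $\mathbb E\int\Lambda_x1\{x\text{ not good}\}\,\nu(dx)\to0$. Together with Proposition 13, this gives
$$\int\Lambda_x1\{x\text{ good}\}\,\nu(dx)\ge\tfrac12\qquad\text{whp under }\mathbb P.$$

By Lemma 12, the ball of radius $\delta$ around any one critical point carries mass at most $\exp(-N\Sigma(u)+C\delta N+o(N))$. So whp there are at least $\exp(N\Sigma(u)-C\delta N-o(N))$ critical points with energy within $1/N$ of $u$. If $u<-E_\infty$, there are at least this many local minima.

Let $\delta\downarrow0$. Then optimize over $u\in B\cap(-E_0,E_0)$ for (b), and over $u\in B\cap(-E_0,-E_\infty)$ for (c). With Section 4.3, this proves Theorem 1. ∎
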